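\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\p}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title[Conjugacy in abelian-by-nilpotent groups]{The Conjugacy Problem for abelian-by-nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented abelian-by-nilpotent group with undecidable Conjugacy Problem, and prove that the Isomorphism Problem for such groups is also undecidable.
The groups are linear, and come from encoding linear differential equations as twisted conjugacy in metabelian groups.
\end{abstract}

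\maketitle

\section{Introduction}
A group is \emph{abelian-by-nilpotent}, respectively \emph{abelian-by-polycyclic}, if it has an abelian normal subgroup with nilpotent, respectively polycyclic, quotient.
The study of finitely generated abelian-by-polycyclic groups goes back to Hall \cite{Hall54}.
They are residually finite \cite{Hall59, Jategaonkar, Roseblade} and have decidable Word Problem \cite{BCM}, and in the abelian-by-nilpotent case membership in finitely generated subgroups is decidable as well \cite{Romanovskii}.
The Conjugacy Problem is decidable in the two basic subclasses: for polycyclic groups by work of Remeslennikov and Formanek \cite{Remeslennikov, Formanek}, and for finitely generated metabelian groups by a 1982 theorem of Noskov \cite{Noskov}.
Whether it is decidable in every finitely generated abelian-by-polycyclic group, or even in every abelian-by-nilpotent one, has to our knowledge remained open; see \cite{Miller92} and \cite[Chapter 9]{LennoxRobinson} for surveys of these problems.

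We answer both questions in the negative.
Call a subset of a finitely generated group \emph{non-recursive} if no algorithm determines whether a word in the generators represents one of its elements.

\begin{theorem}[Theorem \ref{thm:CPBODY}]
\label{thm:CP}
There is a finitely presented abelian-by-nilpotent group with a non-recursive conjugacy class, and so with undecidable Conjugacy Problem.
It is a torsion-free group of triangular real matrices, and an extension of an abelian group by a nilpotent group of class two.
\end{theorem}

By Noskov's theorem, ``class two'' cannot be improved.

\p{Solvable groups}
Kharlampovich found a finitely presented solvable group of derived length three with undecidable Word Problem \cite{Kharlampovich}, and Baumslag, Gildenhuys and Strebel proved that the Isomorphism Problem is undecidable for finitely presented solvable groups of this derived length \cite{BGS}.
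These constructions depend on undecidable Word Problems, which do not occur in Hall's class.
Finitely presented residually finite solvable groups can have Word Problems of arbitrarily high complexity \cite{KMS}, but we know of no earlier such group with undecidable Conjugacy Problem.

The Isomorphism Problem is decidable for polycyclic groups \cite{Segal90}.
Our construction shows that this, too, fails in Hall's class.
Thus, of Dehn's three problems, only the Word Problem is decidable there.

\begin{theorem}[Theorem \ref{thm:IsoBODY}]
\label{thm:Iso}
There is a computable sequence of finite presentations of groups $G_*, G_0, G_1, \ldots$ such that no algorithm with input $m$ determines if $G_m\cong G_*$.
Each of these groups is a torsion-free group of triangular real matrices, and an extension of an abelian group by a nilpotent group of class two.
\end{theorem}

\p{Linear groups}
Miller constructed finitely presented residually finite groups with undecidable Conjugacy Problem \cite{Miller71}, and Bogopolski, Martino and Ventura gave linear examples of the form $\Z^4\rtimes F$ with $F$ free \cite{BMV}.
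All of these contain non-abelian free subgroups.
The solvable group of Theorem \ref{thm:CP} is linear over a field of rational functions in several variables.
If we ask only for a solvable group then one variable is enough, in any characteristic.

\begin{theorem}[Theorem \ref{thm:LinearBODY}]
\label{thm:Linear}
Let $\mathbb{K}$ be a field which is not algebraic over its prime field.
There is a finitely presented group of triangular matrices over $\mathbb{K}$, solvable of derived length three, with a non-recursive conjugacy class.
\end{theorem}

Over the remaining fields, a finitely generated solvable linear group is finite or has finite rank; see \cite{Robinson} for positive results in that setting.

\p{Twisted conjugacy}
Let $\phi$ be an endomorphism of a group $H$.
Elements $g, h\in H$ are \emph{$\phi$-twisted conjugate} if $g=c^{-1}h\phi(c)$ for some $c\in H$.
Our starting point is Logan's solution to the Conjugacy Problem for ascending HNN-extensions of free groups \cite{Logan}, which develops the approach of Bogopolski, Martino, Maslakova and Ventura to free-by-cyclic groups \cite{BMMV}.
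We take two steps from it.
The first converts conjugacy in a mapping torus into twisted conjugacy in the base group.
The second adjoins marker letters to the base group, so that a twisted conjugacy equation has a solution exactly when an extended endomorphism fixes an element carrying the markers.

For free groups these steps lead to an algorithm, because fixed subgroups can be computed.
We apply them to a metabelian base group, in which the fixed elements are the solutions of a system of linear partial differential equations.
The first step then turns the following result into Theorem \ref{thm:CP}, and the second step leads to Theorem \ref{thm:Iso}.

\begin{theorem}[Theorem \ref{thm:TwBODY}]
\label{thm:Tw}
There is a finitely presented metabelian group $H$ with an automorphism $\phi$ such that the $\phi$-twisted conjugacy class of the identity is non-recursive.
The induced automorphism $\phi_{\mathrm{ab}}$ of $H/[H, H]$ satisfies $(\phi_{\mathrm{ab}}-1)^2=0$.
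\end{theorem}

Ventura and Roman'kov proved that $\phi$-twisted conjugacy is decidable in a finitely generated metabelian group whenever $\phi_{\mathrm{ab}}=1$ \cite{VenturaRomankov}, so their theorem does not extend to all automorphisms, or even to this next case.
Twisted conjugacy is decidable for all endomorphisms of polycyclic groups \cite{Romankov10} and of solvable Baumslag--Solitar groups \cite{Roy}.

Our other ingredients are also borrowed.
Hilbert's tenth problem is turned into a differential equation by means of the operators $x_i\,\partial/\partial x_i$, a device found in work of Adler and of Denef and Lipshitz \cite{Adler, DenefLipshitz}; see also \cite{AbramovPetkovsek}.
For earlier applications of Hilbert's tenth problem to more general equations in metabelian groups, see \cite{Romankov79, Dong}.
Finite presentations are obtained by Baumslag's method of inverting $1+x$ \cite{Baumslag}.
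Theorem \ref{thm:Linear} uses the arithmetic encoding of counter machines due to Minsky and Conway \cite{Minsky, Conway}.

\p{Outline of the paper}
Section \ref{sec:Twisted} attaches a metabelian group and an automorphism to any first-order differential operator, and identifies the image of the operator inside a twisted conjugacy class.
Section \ref{sec:PDE} gives an operator whose image is undecidable.
Section \ref{sec:Presentations} shows that our groups are finitely presented and linear.
Theorems \ref{thm:CP}, \ref{thm:Iso} and \ref{thm:Tw} are proved in Section \ref{sec:Main}, and Theorem \ref{thm:Linear} in Section \ref{sec:OneVariable}.


\section{Twisted conjugacy}
\label{sec:Twisted}
For an automorphism $\phi$ of a group $H$, the \emph{mapping torus} of $\phi$ is the group $H\rtimes\langle t\rangle$, where $t$ has infinite order and $tht^{-1}=\phi(h)$ for $h\in H$.
We need only the following case of the reduction in \cite{BMMV} and \cite[Section 6]{Logan}.

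\begin{lemma}
\label{lem:reduction}
Elements $g, h\in H$ are $\phi$-twisted conjugate if and only if $gt$ and $ht$ are conjugate in the mapping torus of $\phi$.
\end{lemma}

\begin{proof}
Every element of the mapping torus can be written as $(ht)^jc$ with $j\in\Z$ and $c\in H$.
Conjugating $ht$ by this element gives $c^{-1}htc=c^{-1}h\phi(c)t$.
\end{proof}

\p{First-order operators}
Fix $n\geq1$, and let
\[
S:=\Z\left[x_i^{\pm1}, (1+x_i)^{-1}\mid 0\leq i\leq n\right].
\]
This is a subring of the field $K:=\Q(x_0, \ldots, x_n)$, and it is preserved by the commuting derivations $\theta_i:=x_i\,\partial/\partial x_i$.
We apply these derivations to vectors coordinatewise.

Let $U=S^r$ and $V=S^s$, with $r, s\geq1$.
A \emph{first-order operator} is a map $L:U\to V$ of the form
\[
L(u)=Eu+\sum_{i=0}^nE_i\theta_i(u),
\]
where $E, E_0, \ldots, E_n$ are $s\times r$ matrices over $S$.
We call $E_0, \ldots, E_n$ the \emph{leading matrices} of $L$.
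The map $L$ is additive, and for $f\in S$ and $u\in U$ it satisfies
\begin{equation}
\label{eq:Leibniz}
L(fu)=fL(u)+\sum_{i=0}^n\theta_i(f)E_iu.
\end{equation}

\p{A nilpotent group}
Let $A$ be the group of units of $S$ generated by the elements $x_i$ and $1+x_i$.
By unique factorisation, $A$ is free abelian on these $2n+2$ elements.
Note that $A$ spans $S$ additively.
Let $C=\{z_a\mid a\in A\}$ be a second copy of $A$, so $z_{ab}=z_az_b$, and put $Q_0:=A\times C$.
Define $Q:=Q_0\rtimes\langle t\rangle$, with $t$ of infinite order, by
\begin{equation}
\label{eq:Q}
tat^{-1}=az_a,\qquad tz_at^{-1}=z_a\qquad(a\in A).
\end{equation}
Then $[Q, Q]=C$ is central, so $Q$ is a finitely generated torsion-free nilpotent group of class two.

Given a first-order operator $L$ and an element $a\in A$, define the matrix
\[
D_a:=\sum_{i=0}^na^{-1}\theta_i(a)E_i.
\]
The product rule gives $D_{ab}=D_a+D_b$, while \eqref{eq:Leibniz} gives $L(au)=aL(u)+aD_au$.

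\begin{lemma}
\label{lem:action}
The following formulas define an action of $Q$ on the abelian group $M:=U\oplus V$:
\begin{align*}
a\cdot(u, v)&=(au, av),\\
z_a\cdot(u, v)&=(u, v+D_au),\\
t\cdot(u, v)&=(u, v+L(u)).
\end{align*}
\end{lemma}

\begin{proof}
Each of these maps is an additive bijection.
The maps $z_a$ are $S$-linear, so they commute with the scalars from $A$, and they give an action of $C$ because $D_{ab}=D_a+D_b$.
They also commute with $t$, since neither they nor $t$ change $u$.
Finally,
\[
tat^{-1}\cdot(u, v)=\big(au,\ av-aL(u)+L(au)\big)=(au,\ av+aD_au)=az_a\cdot(u, v),
\]
which is the remaining relation in \eqref{eq:Q}.
\end{proof}

\p{The groups of an operator}
Using this action, define
\[
H(L):=M\rtimes Q_0\qquad\text{and}\qquad G(L):=M\rtimes Q.
\]
Both groups are torsion-free.
The group $H(L)$ is metabelian, and depends only on the leading matrices of $L$.
The group $G(L)$ is an extension of an abelian group by a nilpotent group of class two.
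It is also the mapping torus of the automorphism $\phi_L$ of $H(L)$ given by conjugation by $t$.
We regard $U$ and $V$ as subgroups of $M$.

For $w\in M$, the commutator of $1+x_0\in A$ with $w$ is $(1+x_0)w-w=x_0w$.
As $x_0$ is a unit of $S$, we have
\begin{equation}
\label{eq:commutator}
[A, M]=M.
\end{equation}

\begin{proposition}
\label{prop:class}
The $\phi_L$-twisted conjugacy class of the identity of $H(L)$ intersects $M$ in precisely the subgroup $L(U)$ of $V$.
\end{proposition}

\begin{proof}
Write $\phi=\phi_L$, and write $c\in H(L)$ as $c=qw$ with $q\in Q_0$ and $w=(u, v)\in M$.
Then
\[
c^{-1}\phi(c)=w^{-1}\cdot q^{-1}\phi(q)\cdot\phi(w).
\]
This lies in $M$ if and only if $\phi(q)=q$, and in that case it equals $t\cdot w-w=(0, L(u))$.
Taking $q=1$, we see that every element of $L(U)$ arises.
\end{proof}


\section{Differential equations}
\label{sec:PDE}
We now choose the operator.
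Write $\N$ for the non-negative integers, and fix for the rest of the paper a set $X\subset\N$ which is recursively enumerable but not recursive.
We use the solution to Hilbert's tenth problem in the following form, where the variables may range over $\Z$ by Lagrange's four-square theorem.

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich, see \cite{Matiyasevich}]
\label{thm:H10}
There exist $n\geq1$ and $p\in\Z[k_0, \ldots, k_n]$ such that $m\in\N$ lies in $X$ if and only if $p(m, k_1, \ldots, k_n)=0$ for some $k_1, \ldots, k_n\in\Z$.
\end{theorem}

From now on, $n$ and $p$ are as in this theorem.
Since $1+x_i$ is invertible as a power series, $S$ embeds in the ring $\Z[[x_0, \ldots, x_n]][x_0^{-1}, \ldots, x_n^{-1}]$.
So every $f\in S$ has an expansion $f=\sum_kc_kx^k$, where $k$ ranges over $\Z^{n+1}$, $c_k\in\Z$ and $x^k:=x_0^{k_0}\cdots x_n^{k_n}$.
A derivation of $S$ is determined by its values on the $x_i$, so the $\theta_i$ act term by term:
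\begin{equation}
\label{eq:termwise}
\theta_i(f)=\sum_kk_ic_kx^k,\qquad p(\theta_0, \ldots, \theta_n)(f)=\sum_kp(k)c_kx^k.
\end{equation}
In particular, the only elements of $S$ killed by every $\theta_i$ are the integers.

\begin{proposition}
\label{prop:operator}
There is a first-order operator $L:U\to V$ such that the vectors $b_m:=(0, \ldots, 0, x_0^m)\in V$, for $m\in\N$, satisfy the following.
\begin{enumerate}
\item\label{op:yes} If $m\in X$ then $b_m\in L(U)$.
\item\label{op:no} If $m\notin X$ then no non-zero integer multiple of $b_m$ lies in $L(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d$ be the degree of $p$, and write $p=\sum_{\mu}p_{\mu}k^{\mu}$, where $\mu$ ranges over the vectors in $\N^{n+1}$ whose coordinate sum $|\mu|$ is at most $d$.
Let $\epsilon_0, \ldots, \epsilon_n$ be the standard basis of $\Z^{n+1}$.
A vector $u\in U$ will have one coordinate $f_{\mu}$ for each such $\mu$, and further coordinates $g_1, \ldots, g_n$.
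The coordinates of $L(u)$ are, in order,
\begin{gather}
\theta_i(f_{\mu})-f_{\mu+\epsilon_i}\qquad(0\leq i\leq n,\ |\mu|<d),\label{eq:L1}\\
\sum_{\mu}p_{\mu}f_{\mu},\label{eq:L2}\\
f_0-\sum_{i=1}^n(x_i-1)g_i.\label{eq:L3}
\end{gather}
This defines a first-order operator.

Suppose $m\in X$, and choose a zero $k=(m, k_1, \ldots, k_n)$ of $p$.
Setting $f_{\mu}:=k^{\mu}x^k$ makes \eqref{eq:L1} and \eqref{eq:L2} vanish.
The Laurent polynomial $x^k-x_0^m$ lies in the ideal generated by $x_1-1, \ldots, x_n-1$, so the $g_i$ can be chosen to make \eqref{eq:L3} equal to $x_0^m$.
This proves (\ref{op:yes}).

Suppose $m\notin X$, and that $L(u)=\lambda b_m$ with $\lambda\in\Z$.
As \eqref{eq:L1} vanishes, $f_{\mu}=\theta_0^{\mu_0}\cdots\theta_n^{\mu_n}(f_0)$ for every $\mu$.
As \eqref{eq:L2} vanishes, it follows that $p(\theta_0, \ldots, \theta_n)(f_0)=0$.
By \eqref{eq:termwise}, every exponent $k$ appearing in the expansion of $f_0$ is a zero of $p$, and so has $k_0\neq m$.

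Let $S'$ be the subring of $S$ generated by $x_i^{\pm1}$ and $(1+x_i)^{-1}$ for $1\leq i\leq n$.
The ring $S$ is spanned over $S'$ by the elements $x_0^j(1+x_0)^{-l}$, so taking the coefficient of $x_0^m$ in an expansion defines an $S'$-linear map $\pi:S\to S'$.
We have just seen that $\pi(f_0)=0$.
Applying $\pi$ to the last coordinate of $L(u)=\lambda b_m$ therefore gives
\[
-\sum_{i=1}^n(x_i-1)\pi(g_i)=\lambda.
\]
There is a ring homomorphism $S'\to\Q$ sending each $x_i$ to $1$, and it sends the left-hand side to $0$.
Hence $\lambda=0$, which proves (\ref{op:no}).
\end{proof}


\section{Presentations and matrices}
\label{sec:Presentations}
Here we prove that $G(L)$ is finitely presented and linear, for every first-order operator $L$.

\subsection{Finite presentations}
For an abelian group $A$ and a homomorphism $\chi:A\to\R$, write $A_{\chi}$ for the monoid $\{a\in A\mid\chi(a)\geq0\}$.

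\begin{theorem}[Bieri--Strebel, \cite{BieriStrebel}]
\label{thm:BS}
Let $A$ be a finitely generated abelian group and $M$ a finitely generated $\Z[A]$-module.
Suppose that, for every non-zero homomorphism $\chi:A\to\R$, the module $M$ is finitely generated over at least one of $\Z[A_{\chi}]$ and $\Z[A_{-\chi}]$.
Then every extension of $M$ by $A$ is finitely presented.
\end{theorem}

The next lemma is essentially due to Baumslag \cite{Baumslag}.
We state it in enough generality for Section \ref{sec:OneVariable}.

\begin{lemma}
\label{lem:Baumslag}
Let $\Bbbk$ be $\Z$ or a finite field of prime order.
For each of finitely many variables $x_i$, let $y_i\in\Bbbk[x_i]$ be monic and non-constant, with constant term $1$.
Let $R$ be the ring obtained from $\Bbbk$ by adjoining all $x_i^{\pm1}$ and $y_i^{-1}$, and let $A_R$ be the group of units generated by the $x_i$ and $y_i$.
Then $R^d\rtimes A_R$ is finitely presented for all $d\geq1$, where $A_R$ acts by scalars.
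\end{lemma}

\begin{proof}
The natural map $\Z[A_R]\to R$ is onto.
Let $\chi:A_R\to\R$ be a non-zero homomorphism, and choose $i$ such that $\chi(x_i)$ and $\chi(y_i)$ are not both zero.
In $R$ we have a relation
\[
y_i=1+c_1x_i+\cdots+c_{e-1}x_i^{e-1}+x_i^e,\qquad c_j\in\Z,\quad e\geq1.
\]
We claim that, after possibly replacing $\chi$ with $-\chi$, the minimum of $\chi$ on the list $y_i, 1, x_i, \ldots, x_i^e$ is attained only once, and at one of $y_i$, $1$, $x_i^e$.
If $\chi(x_i)=0$ then $y_i$ has this property.
Otherwise we may assume that $\chi(x_i)>0$.
Then $1$ has the property for $\chi$ if $\chi(y_i)>0$, and $x_i^e$ has it for $-\chi$ if $\chi(y_i)\leq0$.

Dividing the relation by this minimal term, we obtain $\lambda\in\Z[A_R]$ which maps to $1\in R$ and is supported on elements where $\chi>0$.
For any $a\in A_R$ and all large $j$, the element $a\lambda^j$ lies in $\Z[(A_R)_{\chi}]$ and maps to $a\in R$.
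So $\Z[(A_R)_{\chi}]\to R$ is onto, and Theorem \ref{thm:BS} applies.
\end{proof}

\begin{proposition}
\label{prop:fp}
The groups $H(L)$ and $G(L)$ are finitely presented.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:Baumslag}, the group $M\rtimes A=S^{r+s}\rtimes A$ is finitely presented.
We have $H(L)=(M\rtimes A)\rtimes C$ and $G(L)=H(L)\rtimes\langle t\rangle$, and a semidirect product of finitely presented groups is finitely presented.
\end{proof}

\subsection{Matrices}
The action of $t$ on $M$ is not $S$-linear in general.
It becomes linear once the derivatives of $u$ are treated as additional coordinates.

\begin{proposition}
\label{prop:linear}
The group $G(L)$ is isomorphic to a group of triangular matrices over $K$, and hence over $\R$.
\end{proposition}

\begin{proof}
Let $\widehat{M}:=K^r\oplus(K^r)^{n+1}\oplus K^s$, with elements written $\xi=(u, (u_i)_i, v)$.
Define $K$-linear maps of $\widehat{M}$ by
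\begin{align*}
a\cdot\xi&=\big(au,\ (au_i+\theta_i(a)u)_i,\ av\big),\\
z_a\cdot\xi&=\big(u,\ (u_i)_i,\ v+D_au\big),\\
t\cdot\xi&=\Big(u,\ (u_i)_i,\ v+Eu+\sum_iE_iu_i\Big).
\end{align*}
The first formula is an action of $A$ by the product rule.
The second is an action of $C$, and commutes with the other two.
The map $tat^{-1}$ agrees with $a$ on the first two summands, and its last component is
\[
a\Big(v-Eu-\sum_iE_iu_i\Big)+aEu+\sum_iE_i\big(au_i+\theta_i(a)u\big)=av+aD_au.
\]
So $tat^{-1}$ acts as $az_a$, and we have a representation of $Q$.
It is triangular, because each generator acts on each of the three summands by a scalar, up to terms from the earlier summands.

The map $\iota:M\to\widehat{M}$ given by $\iota(u, v)=(u, (\theta_i(u))_i, v)$ is additive, injective and $Q$-equivariant.
Hence $G(L)$ acts affinely on $\widehat{M}$, with $w\in M$ acting as translation by $\iota(w)$.
Adding a homogeneous coordinate gives a triangular representation of $G(L)$ which is faithful on $M$.
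The quotient $G(L)/M=Q$ is finitely generated, torsion-free and nilpotent, so has a faithful representation by unitriangular integer matrices \cite[Chapter 5]{Segal83}.
The direct sum of these two representations is faithful on $G(L)$.
Lastly, $K$ embeds in $\R$ by sending the $x_i$ to algebraically independent numbers.
\end{proof}


\section{Abelian-by-nilpotent groups}
\label{sec:Main}

\subsection{The Conjugacy Problem}
We can now assemble the proofs of Theorems \ref{thm:Tw} and \ref{thm:CP}.

\begin{theorem}[Theorem \ref{thm:Tw}]
\label{thm:TwBODY}
There is a finitely presented metabelian group $H$ with an automorphism $\phi$ such that the $\phi$-twisted conjugacy class of the identity is non-recursive.
The induced automorphism $\phi_{\mathrm{ab}}$ of $H/[H, H]$ satisfies $(\phi_{\mathrm{ab}}-1)^2=0$.
\end{theorem}

\begin{proof}
Let $L$ be the operator of Proposition \ref{prop:operator}, and put $H:=H(L)$ and $\phi:=\phi_L$.
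This metabelian group is finitely presented by Proposition \ref{prop:fp}.
In $H$ we have $b_m=x_0^mb_0x_0^{-m}$, so a word representing $b_m$ can be computed from $m$.
By Propositions \ref{prop:class} and \ref{prop:operator}, $b_m$ is $\phi$-twisted conjugate to the identity if and only if $m\in X$, and this cannot be decided.

By \eqref{eq:commutator} we have $H/[H, H]=Q_0$.
By \eqref{eq:Q}, the map $\phi_{\mathrm{ab}}-1$ sends $Q_0$ into $C$ and kills $C$.
\end{proof}

\begin{theorem}[Theorem \ref{thm:CP}]
\label{thm:CPBODY}
There is a finitely presented abelian-by-nilpotent group with a non-recursive conjugacy class, and so with undecidable Conjugacy Problem.
It is a torsion-free group of triangular real matrices, and an extension of an abelian group by a nilpotent group of class two.
\end{theorem}

\begin{proof}
Take $G(L)$, where $L$ is the operator of Proposition \ref{prop:operator}.
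It has the stated structure by its construction and by Propositions \ref{prop:fp} and \ref{prop:linear}.
By Lemma \ref{lem:reduction} and the previous proof, $x_0^mb_0x_0^{-m}t$ is conjugate to $t$ if and only if $m\in X$.
So the conjugacy class of $t$ is non-recursive.
\end{proof}

\subsection{The Isomorphism Problem}
We first show that the abstract group $G(L)$ detects the size of the kernel of $L$.
For a first-order operator $L:S^r\to S^s$, write $\rho(L)$ for the dimension of the $K$-subspace of $K^r$ spanned by $\ker L$.

\begin{lemma}
\label{lem:invariant}
Let $L, L':U\to V$ be first-order operators.
If $G(L)\cong G(L')$ then $\rho(L)=\rho(L')$.
\end{lemma}

\begin{proof}
Write $M$ and $M'$ for the $Q$-modules defined by $L$ and $L'$.
As $Q$ has class two, \eqref{eq:commutator} shows that $M$ is the third term of the lower central series of $G(L)$, and likewise for $M'$.
An isomorphism $G(L)\to G(L')$ therefore induces an automorphism $\psi$ of $Q$ and an additive bijection $\Psi:M\to M'$ such that
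\[
\Psi(q\cdot w)=\psi(q)\cdot\Psi(w)\qquad(q\in Q,\ w\in M).
\]

Let $W:=\langle t\rangle C$, so that $Q/W=A$, and let $\varepsilon:\Z[Q]\to S$ be the surjective ring homomorphism induced by $Q\to A\subset S$.
An element $\lambda\in\Z[Q]$ acts on both $V$ and $M/V$ as the scalar $\varepsilon(\lambda)$.
As $S$ is a domain, $\lambda$ acts nilpotently on $M$ if and only if $\varepsilon(\lambda)=0$.
The same holds for $M'$, so $\psi(\ker\varepsilon)=\ker\varepsilon$.
Thus $\psi$ induces a ring automorphism $\overline{\psi}$ of $S$.
Moreover $\psi(W)=W$, because $W=\{q\in Q\mid\varepsilon(q)=1\}$.

The automorphism $\psi$ also preserves $C=[Q, Q]$, and $W/C$ is infinite cyclic, so $\psi(t)^{\pm1}\in tC$ for some choice of sign.
By \eqref{eq:Q} we have $a^{-1}ta=tz_a$, so every element of $tC$ is conjugate to $t$.
Hence $\psi(t)=qt^{\pm1}q^{-1}$ for some $q\in Q$, and $\Psi$ maps the $t$-fixed subgroup of $M$ onto the $q$-translate of the $t$-fixed subgroup of $M'$.
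Consequently, $\Psi$ identifies the $Q$-submodules generated by these two fixed subgroups.

The $t$-fixed subgroup of $M$ is $\ker L\oplus V$, and the $Q$-submodule which it generates is $(S\cdot\ker L)\oplus V$, where $S\cdot\ker L$ denotes the $S$-span.
So $\Psi$ induces a $\overline{\psi}$-semilinear bijection
\[
U/(S\cdot\ker L)\to U/(S\cdot\ker L').
\]
Such a bijection preserves the rank of an $S$-module, and here the ranks are $r-\rho(L)$ and $r-\rho(L')$.
\end{proof}

Next we adjoin a marker, in the manner of \cite[Lemma 2.2]{Logan}.
Given a first-order operator $L:U\to V$ and a vector $b\in V$, define
\begin{align*}
L_b:U\oplus S&\to V\oplus S^{n+1},\\
(u, h)&\mapsto\big(L(u)+hb,\ (\theta_0(h), \ldots, \theta_n(h))\big).
\end{align*}
This is a first-order operator.
Its leading matrices are $E_i^+(u, h)=(E_iu, h\epsilon_i)$, where $\epsilon_0, \ldots, \epsilon_n$ is the standard basis of $S^{n+1}$, and they do not depend on $b$.
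By \eqref{eq:termwise},
\begin{equation}
\label{eq:marker}
\ker L_b=\{(u, h)\mid h\in\Z,\ L(u)=-hb\}.
\end{equation}
So $b\in L(U)$ if and only if $\phi_{L_b}$ fixes an element of $U\oplus S$ whose marker $h$ equals $1$.
We compare $L_b$ with the operator $L_0$ given by $b=0$.

\begin{lemma}
\label{lem:marker}
If $b\in L(U)$ then $G(L_b)\cong G(L_0)$.
If no non-zero integer multiple of $b$ lies in $L(U)$ then $G(L_b)\not\cong G(L_0)$.
\end{lemma}

\begin{proof}
Suppose $b=L(c)$ with $c\in U$.
Define $S$-linear automorphisms of $U\oplus S$ and $V\oplus S^{n+1}$ by
\[
\alpha(u, h):=(u+hc,\ h),\qquad\beta(v, (h_i)_i):=\Big(v+\sum_ih_iE_ic,\ (h_i)_i\Big).
\]
Using \eqref{eq:Leibniz} in the first line, we have
\begin{align*}
L_0\alpha(u, h)&=\Big(L(u)+hb+\sum_i\theta_i(h)E_ic,\ (\theta_i(h))_i\Big)=\beta L_b(u, h),\\
E_i^+\alpha(u, h)&=(E_iu+hE_ic,\ h\epsilon_i)=\beta E_i^+(u, h).
\end{align*}
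Thus $\alpha\oplus\beta$ intertwines the actions of $t$ and of $C$, and it commutes with $A$.
It is therefore an isomorphism from the $Q$-module of $L_b$ to that of $L_0$, and so $G(L_b)\cong G(L_0)$.

Now suppose that no non-zero integer multiple of $b$ lies in $L(U)$.
By \eqref{eq:marker}, $\ker L_b=\ker L\oplus0$, whereas $\ker L_0=\ker L\oplus\Z$.
Hence $\rho(L_0)=\rho(L_b)+1$, and the groups are not isomorphic by Lemma \ref{lem:invariant}.
\end{proof}

\begin{theorem}[Theorem \ref{thm:Iso}]
\label{thm:IsoBODY}
There is a computable sequence of finite presentations of groups $G_*, G_0, G_1, \ldots$ such that no algorithm with input $m$ determines if $G_m\cong G_*$.
Each of these groups is a torsion-free group of triangular real matrices, and an extension of an abelian group by a nilpotent group of class two.
\end{theorem}

\begin{proof}
Let $L$ and $b_m$ be as in Proposition \ref{prop:operator}, and put $G_*:=G(L_0)$ and $G_m:=G(L_{b_m})$.
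These groups have the stated structure by their construction and Proposition \ref{prop:linear}.
By Proposition \ref{prop:operator} and Lemma \ref{lem:marker}, $G_m\cong G_*$ if and only if $m\in X$.

It remains to compute the presentations.
The group $H^+:=H(L_b)$ does not depend on $b$.
By Proposition \ref{prop:fp} we may fix a finite presentation of it, whose generators are a basis of $A$, a basis of $C$, and the standard $S$-basis of the module.
A presentation of $G(L_b)$ is obtained by adding the generator $t$, and the relation $tgt^{-1}=\phi_{L_b}(g)$ for each generator $g$ of $H^+$.
Only one of these relations depends on $b$, namely $tet^{-1}=eb$ for the marker $e:=(0, 1)\in U\oplus S$.
In $G_*$ it reads $tet^{-1}=e$, and in $G_m$ it reads $tet^{-1}=ex_0^mb_0x_0^{-m}$.
\end{proof}


\section{On solvable linear groups in one variable}
\label{sec:OneVariable}
We finish by proving Theorem \ref{thm:Linear}.
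Once again a conjugacy class will detect the image of an additive operator, but derivations are replaced by substitutions $x\mapsto x^j$.
The elements being compared now lie in an abelian normal subgroup, so the obstruction is an orbit problem, as in \cite{BMV}.

Let $\mathbb{K}$ be a field containing an element $x$ which is transcendental over the prime field, and let $\Bbbk$ be the subring of $\mathbb{K}$ generated by $1$.

\p{Counter machines}
A \emph{counter machine} has finitely many counters with values in $\N$, and states $0, \ldots, N-1$, where $N\geq2$.
State $0$ is the halting state.
Every other state $\sigma$ carries a single instruction, of one of two kinds:
\begin{enumerate}
\item[(a)] add one to counter $j$ and go to state $\sigma'$;
\item[(b)] if counter $j$ is non-zero then subtract one from it and go to state $\sigma'$, and otherwise go to state $\sigma''$.
\end{enumerate}
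There is a counter machine which, started in state $1$ with counters $(m, 0, \ldots, 0)$, halts if and only if $m\in X$ \cite{Minsky}.
By adding instructions, we may assume that it empties its counters before halting.

\begin{lemma}
\label{lem:substitution}
There exist a finite set $I\subset\Z$, integers $P, N\geq1$, and integers $\gamma_{\beta}\geq1$ and $\delta_{\beta}$ for $\beta\in I$, such that for all $m\in\N$ the equation
\begin{equation}
\label{eq:functional}
\sum_{\beta\in I}\Big(x^{\beta}f_{\beta}(x^P)-x^{\delta_{\beta}}f_{\beta}(x^{\gamma_{\beta}})\Big)=x^{2^mN+1}-x^N
\end{equation}
has a solution with every $f_{\beta}\in\Bbbk[x^{\pm1}]$ if and only if $m\in X$.
\end{lemma}

\begin{proof}
Assign distinct primes $p_1=2, p_2, \ldots, p_l$ to the counters of the above machine.
Encode the configuration with state $\sigma$ and counters $(c_1, \ldots, c_l)$ by the integer $N\nu+\sigma$, where $\nu=p_1^{c_1}\cdots p_l^{c_l}$.
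For all $\nu\in\Z$ and $0<\sigma<N$, define $g(N\nu+\sigma)$ according to the instruction of $\sigma$.
In case (a) it is $Np_j\nu+\sigma'$.
In case (b) it is $N\nu/p_j+\sigma'$ if $p_j$ divides $\nu$, and $N\nu+\sigma''$ otherwise.
The function $g:\Z\setminus N\Z\to\Z$ performs one step of the machine on encoded configurations.
So if $Y$ is the set of integers whose forward $g$-orbit contains $N$, then $2^mN+1\in Y$ if and only if $m\in X$.

Put $P:=Np_1\cdots p_l$ and $I:=\{0, \ldots, P-1\}\setminus N\Z$.
On each residue class modulo $P$, both $\sigma$ and the divisibility of $\nu$ by $p_j$ are constant.
Hence for $\beta\in I$ there are integers $\gamma_{\beta}\geq1$ and $\delta_{\beta}$ with $g(Pi+\beta)=\gamma_{\beta}i+\delta_{\beta}$ for all $i\in\Z$.
The values taken by the left-hand side of \eqref{eq:functional} are then exactly the $\Bbbk$-linear combinations of the elements $x^j-x^{g(j)}$, for $j\in\Z\setminus N\Z$.

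If $m\in X$ then the right-hand side is a telescoping sum of such elements.
If $m\notin X$, consider the $\Bbbk$-linear map $\Bbbk[x^{\pm1}]\to\Bbbk$ sending $x^j$ to $1$ if $j\in Y$, and to $0$ otherwise.
For $j\notin N\Z$ we have $j\in Y$ if and only if $g(j)\in Y$, so this map kills every $x^j-x^{g(j)}$.
It sends the right-hand side of \eqref{eq:functional} to $-1$, so there is no solution.
\end{proof}

\p{Two localisations}
To obtain a finitely presented group we must let the unknowns $f_{\beta}$ have denominators.
We remove these again by using two different denominators at once.
Put $y_1:=1+x$ and $y_2:=1+x+x^2$, and for $i=1, 2$ define
\[
R_i:=\Bbbk[x^{\pm1}, y_i^{-1}],\qquad
B_i:=\left\{\begin{pmatrix}1&f\\0&a\end{pmatrix}\ \middle|\ f\in R_i,\ a\in\langle x, y_i\rangle\right\}.
\]
The group $B_i$ is isomorphic to $R_i\rtimes\langle x, y_i\rangle$, so it is metabelian, and finitely presented by Lemma \ref{lem:Baumslag}.
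As $y_2-xy_1=1$, any power of $y_1$ and any power of $y_2$ together generate the unit ideal of $\Bbbk[x^{\pm1}]$.
Therefore
\begin{equation}
\label{eq:intersection}
R_1\cap R_2=\Bbbk[x^{\pm1}].
\end{equation}

\begin{theorem}[Theorem \ref{thm:Linear}]
\label{thm:LinearBODY}
Let $\mathbb{K}$ be a field which is not algebraic over its prime field.
There is a finitely presented group of triangular matrices over $\mathbb{K}$, solvable of derived length three, with a non-recursive conjugacy class.
\end{theorem}

\begin{proof}
With the data of Lemma \ref{lem:substitution}, put
\[
y:=y_1y_2(1+x^P)\prod_{\beta\in I}(1+x^{\gamma_{\beta}}),\qquad R:=\Bbbk[x^{\pm1}, y^{-1}]\subset\mathbb{K},\qquad A_R:=\langle x, y\rangle.
\]
Let $T$ be the free $R$-module with coordinates $v$ and $w$, and five further coordinates $v_{\beta}, w_{\beta,1}, \ldots, w_{\beta,4}$ for each $\beta\in I$.
Let $\Pi:=\prod_{\beta\in I}(B_1\times B_2)$.
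An element of $\Pi$ is given by entries $(f_{\beta}, a_{\beta})$ in $B_1$ and $(f'_{\beta}, a'_{\beta})$ in $B_2$, for $\beta\in I$.
We let it act on $T$ by fixing the coordinate $w$ and simultaneously making the replacements
\begin{gather*}
v\mapsto v+\sum_{\beta\in I}\Big(f_{\beta}(x^P)w_{\beta,1}+f_{\beta}(x^{\gamma_{\beta}})w_{\beta,2}\Big),\\
v_{\beta}\mapsto v_{\beta}+f_{\beta}(x)w_{\beta,3}+f'_{\beta}(x)w_{\beta,4},\\
w_{\beta,1}\mapsto a_{\beta}(x^P)w_{\beta,1},\qquad
w_{\beta,2}\mapsto a_{\beta}(x^{\gamma_{\beta}})w_{\beta,2},\\
w_{\beta,3}\mapsto a_{\beta}(x)w_{\beta,3},\qquad
w_{\beta,4}\mapsto a'_{\beta}(x)w_{\beta,4}.
\end{gather*}
By the choice of $y$, each substitution used here is a ring homomorphism into $R$.
Each coordinate $w_{\beta,i}$, together with the coordinate to which it contributes, is thus transformed by the image of a matrix from $B_1$ or $B_2$ under a ring homomorphism.
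As the contributions are added independently, this is an $R$-linear action of $\Pi$.
Let $A_R$ act on $T$ by scalars, and define
\[
G:=T\rtimes(A_R\times\Pi)=(T\rtimes A_R)\rtimes\Pi.
\]

The groups $T\rtimes A_R$ and $\Pi$ are finitely presented by Lemma \ref{lem:Baumslag}, and hence so is $G$.
As $A_R\times\Pi$ is metabelian, $G$ has derived length at most three.
The action of $A_R\times\Pi$ on $T$ is triangular.
It is also faithful, since the coordinate $w$ detects the scalar, and the coordinates $v_{\beta}, w_{\beta,3}, w_{\beta,4}$ then detect the element of $\Pi$.
So the affine action of $G$ on $T$ realises $G$ as a group of triangular matrices over $\mathbb{K}$.

Let $\tau\in T$ have coordinates $v=0$, $w=1$, and
\[
(v_{\beta}, w_{\beta,1}, w_{\beta,2}, w_{\beta,3}, w_{\beta,4})=(0,\ x^{\beta},\ -x^{\delta_{\beta}},\ 1,\ -1)\qquad(\beta\in I).
\]
Let $\tau_m$ be obtained from $\tau$ by setting $v=x^{2^mN+1}-x^N$; a word representing it can be computed from $m$.
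As $T$ is abelian, $\tau$ and $\tau_m$ are conjugate in $G$ if and only if some element of $A_R\times\Pi$ takes $\tau$ to $\tau_m$.

Suppose such an element exists.
The coordinate $w$ shows that its scalar part is $1$.
The coordinate $v_{\beta}$ shows that $f_{\beta}=f'_{\beta}$, so $f_{\beta}\in\Bbbk[x^{\pm1}]$ by \eqref{eq:intersection}.
The coordinate $v$ shows that the $f_{\beta}$ solve \eqref{eq:functional}.
Conversely, any solution of \eqref{eq:functional} in $\Bbbk[x^{\pm1}]$ gives such an element of $\Pi$, on taking $f'_{\beta}=f_{\beta}$ and $a_{\beta}=a'_{\beta}=1$.
By Lemma \ref{lem:substitution}, $\tau_m$ is conjugate to $\tau$ if and only if $m\in X$.
So the conjugacy class of $\tau$ is non-recursive.
By Noskov's theorem \cite{Noskov}, $G$ is not metabelian, and so its derived length is exactly three.
\end{proof}

\p{Remaining questions}
Our methods do not decide the Isomorphism Problem for metabelian groups, nor subgroup membership in abelian-by-polycyclic groups.
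They also say nothing about twisted conjugacy in free metabelian groups: our construction needs elements $z_a$ which act unipotently but non-trivially on the derived subgroup, and a free metabelian group has none.

\end{document}
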